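\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sink}{Sink}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title{Stable sets, Lyapunov exponents and sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a $C^1$-generic diffeomorphism of a closed manifold of
any dimension, Lebesgue almost every point either converges to a periodic
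sink or has a positive upper Lyapunov exponent. Infinitely many sinks are
allowed. In particular, an invariant set without positive exponents has a
stable set of positive volume only if it contains a sink. The main tool is
a closing lemma for sets of positive volume.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d$, and let $f$ be a
diffeomorphism of $M$. The stable set $W^s(\Lambda)$ of a compact invariant
set $\Lambda$ consists of the points $x$ with $\dist(f^n(x),\Lambda)\to0$.
We are interested in which sets can attract positive volume. For a basic
hyperbolic set of a $C^2$ diffeomorphism, Bowen and Ruelle \cite{BR} showed
that only attractors do. Shafikov and Wolf \cite{SW} showed that otherwise
$W^s(\Lambda)$ even has dimension less than $d$. Both results rely on the
expansion that drives volume away from $\Lambda$.

Here we treat orbits without expansion. These include quasi-periodic
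motions, orbits attracted to Feigenbaum sets, and orbits on strange
nonchaotic attractors. We show that for a $C^1$-generic diffeomorphism the
only behavior of this kind which occupies positive volume is convergence to
a periodic orbit. Put
\[
\chi(f,x)=\limsup_{n\to\infty}\frac1n\log\|Df^n(x)\|.
\]
A \emph{sink} is a hyperbolic attracting periodic orbit, and $\Sink(f)$
denotes the union of the basins of all sinks of $f$.

\begin{theorem}\label{main}
There is a residual set $\cR\subset\Diff^1(M)$ such that for $f\in\cR$ and
Lebesgue almost every $x\in M$,
\[
\text{either}\quad x\in\Sink(f)\quad\text{or}\quad\chi(f,x)>0.
\]
\end{theorem}

We assume no dominated splitting, no contraction of volume and no bound on
the number of sinks. So the theorem applies in the Newhouse domains, and to
the generic diffeomorphisms with uncountably many adding machines found by
Bonatti and D\'\i az \cite{BD}. Recall that an invariant probability measure
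is \emph{physical} if it is the limit of the empirical measures
$\frac1n\sum_{t<n}\delta_{f^t(x)}$ for a set of $x$ of positive volume.

\begin{corollary}\label{cor}
Let $f\in\cR$.
\begin{enumerate}
\item[(i)] Suppose that no invariant measure on the compact invariant set
$\Lambda$ has a positive Lyapunov exponent. Then almost every point of
$W^s(\Lambda)$ converges to a sink. In particular $\vol W^s(\Lambda)>0$ if
and only if $\Lambda$ contains a sink.
\item[(ii)] Every physical measure of $f$ is carried by a sink or has a
positive Lyapunov exponent on a set of positive measure.
\end{enumerate}
\end{corollary}

Describing Lebesgue almost every orbit of a typical system is the aim of the
program of Palis \cite{Pa}. For $C^1$-generic dissipative diffeomorphisms
much more is known about topologically generic points \cite{BC} and generic
invariant measures \cite{ABC} than about volume. A theorem of A.~Ara\'ujo
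describes almost every orbit on surfaces, provided that there are finitely
many sinks; see \cite{AMS}. Physical measures at fixed points are studied in
\cite{GGS}. Orbits on which the time averages of $\log\|Df^k\|$ are negative
converge to sinks for every $C^1$ diffeomorphism, by the argument of Pliss;
see \cite{Pl}, \cite{Ar}. The new case in Theorem~\ref{main} is that of
exponent zero. The conservative picture is the opposite one: by Bochi
\cite{Bo}, a generic area-preserving surface diffeomorphism that is not
Anosov has zero exponents almost everywhere.

Theorem~\ref{main} follows from a perturbation result. It is stated in terms
of an averaged exponent (compare \cite{Bu}),
\begin{equation}\label{lambda}
\lambda(f,x)=\inf_{k\ge1}\ \limsup_{n\to\infty}\frac1n\sum_{t=0}^{n-1}
\frac1k\log^+\|Df^k(f^t(x))\|\ \ge\ \chi(f,x).
\end{equation}

\begin{theorem}\label{closing}
There are a dense set $\cD\subset\Diff^1(M)$ and a constant $c_d>0$,
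depending only on $d$, with the following property. For every
$f_0\in\Diff^1(M)$ and every neighborhood $\cU$ of $f_0$ there are $\beta>0$
and a neighborhood $\cU_0\subset\cU$ of $f_0$ such that the following holds.
Let $f\in\cD\cap\cU_0$, let $X$ be a Borel set on which
$\lambda(f,\cdot)<\beta$, and let $V$ be a neighborhood of the closure of
$\bigcup_{n\ge0}f^n(X)$. Then some $g\in\cU$, equal to $f$ outside $V$, has
sinks in $V$ whose basins have total volume at least $c_d\vol X$.
\end{theorem}

The closing lemmas of Pugh \cite{Pu} and Ma\~n\'e \cite{Ma} produce periodic
orbits, but give no control of the volume that these orbits attract. The
point of Theorem~\ref{closing} is that $c_d$ does not depend on $\cU$. To
prove it we close many orbit segments at once and surround them by
contracting tubes. An orbit may be lost if it first meets a tube near its
boundary, where the perturbation is cut off. A counting argument and a
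random choice of the tubes make this event rare.

Several ingredients are adapted from earlier work. Lemma~\ref{KS} is a
variant of Yomdin's quantitative Kupka--Smale theorem \cite{Yo}; see also
\cite{KH}. Spreading a perturbation along an orbit and acting in the
thinnest direction goes back to \cite{Pu}. Avila and Bochi \cite{AB}
compress volume in this way along towers. Exponentially distributed radii
come from graph decompositions \cite{LS}, and Step~6 below is related to
fractional kernels \cite{AH}. Proposition~\ref{exponents} is a random form of
Millionshchikov's rotation method \cite{Mi}.

\smallskip
\noindent{\it Remark.} Theorem~\ref{main} concerns the upper exponent. We do
not prove that the second alternative comes with positive entropy or with a
physical measure, and we obtain no bound on the dimension of the exceptional
set.
\smallskip

Section~2 contains two preparatory lemmas. In Section~3 we prove
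Theorem~\ref{closing}, and in Section~4 we deduce Theorem~\ref{main} and
Corollary~\ref{cor}.

\section{Periodic points and linear contractions}

We write $|x-y|$ for the Riemannian distance, and identify the tangent spaces
at nearby points by parallel transport.

\begin{lemma}\label{KS}
There is a $C^1$-dense set $\cD$ of $C^2$ diffeomorphisms such that each
$f\in\cD$ has the following property for some $\alpha\ge3$ and all large $H$.
Let $\zeta=\exp(-H^\alpha)$, and let $P$ be the set of periodic points of
period at most $H$. Then $P$ is $\zeta$-separated, and
\begin{equation}\label{displacement}
|f^q(w)-w|\ge\zeta\min\{1,\dist(w,P)\}\qquad(w\in M,\ 1\le q\le H).
\end{equation}
\end{lemma}

\begin{proof}
We work in a small $C^2$ neighborhood of a smooth diffeomorphism, and $C$
denotes constants depending on this neighborhood. Let $N=4d+20$. Say that
$f$ has property $E(n,\eta)$ if, whenever $q\le n$ and
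$|f^q(w)-w|\le\eta^N$, all eigenvalues $\mu$ of $Df^q(w)$ satisfy
$\bigl|\log|\mu|\bigr|\ge\eta$. We use this for $n=2^j$ and
$\eta=\eta_0^{A^j}$, where $A=3(d+1)(N+2)+2$ and $\eta_0$ is small. Thus
factors $e^{Cn^2}$ are less than $\eta^{-1/2}$.

Changing $Df^q(w)$ by $\delta$ moves its eigenvalues by at most
$e^{Cn}\delta^{1/d}$. So if $f$ has $E(n,\eta)$, every map that is
$\eta^{N+1}$-close to $f$ in $C^1$ has $E(n,\eta/2)$.

Suppose that $f$ has $E(n,\eta)$, and put $r=\eta^{N+2}$ and $\eta'=\eta^A$.
Cover $M$ by balls of radius $r/40$ whose centers are $r/40$-separated. In
normal coordinates at each center consider the map
$v\mapsto v+\vartheta(v/r)(\xi+tv)$. Here $\vartheta$ equals $1$ on the ball
of radius $1/20$ and vanishes outside the ball of radius $1/10$. Choose all
the parameters $|\xi|,|t|\le r^3$ uniformly and independently. Let $h$ be the
composition of these maps in a fixed order, and let $g=f\circ h$. Then $g$ is
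$Cr$-close to $f$ in $C^2$ and $Cr^2$-close in $C^1$. We claim that $g$ has
$E(2n,\eta')$ with positive probability. Only $n<q\le2n$ needs attention. Let
$|g^q(w)-w|\le\eta'^N$.

Assume first that $|g^i(w)-w|\le2r$ for some $0<i<q$. Then $p=\gcd(i,q)$ is
at most $n$. Writing $p=ui-vq$ with $0\le u,v\le q$ gives
$|g^p(w)-w|\le e^{Cn^2}r\le\eta^{N+1}$. Hence $Dg^q(w)$ is $\eta^N$-close to
$(Dg^p(w))^{q/p}$, and its eigenvalues satisfy
$\bigl|\log|\mu|\bigr|\ge\eta/4$.

Otherwise, let $w'$ be the point nearest to $w$ in a fixed $\eta'^N$-net with
at most $C\eta'^{-Nd}$ points. Then $|f^i(w')-w'|>r$ for $0<i<q$. If $w$
violates $E(2n,\eta')$, then $|g^q(w')-w'|\le e^{Cn}\eta'^N$ and $Dg^q(w')$
has an eigenvalue with $\bigl|\log|\mu|\bigr|<2\eta'$. To bound the
probability of this for a given $w'$, fix all parameters except the pair
$(\xi,t)$ of one ball containing $w'$. The orbit segment meets the support of
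the corresponding map only once. Let $v$ be its position just after this map.
Then $g^q(w')$ depends only on $v$, and $Dg^q(w')$ is $1+t$ times a matrix
depending only on $v$. The pair $(v,t)$ has density at most $Cr^{-3(d+1)}$.
So the probability is at most $e^{Cn}r^{-3(d+1)}\eta'^{Nd+1}$, and its sum
over $w'$ and $q$ is less than $1$. This proves the claim.

The same argument with $q=1$ and a fixed small $r$ gives $E(1,\eta_0)$. The
successive perturbations converge in $C^2$ to a map $f$ which has
$E(2^j,\eta_0^{A^j}/2)$ for all $j$. Take the least $j$ with $2^j\ge H^2$,
and let $\eta=\eta_0^{A^j}/2$. If $q\le H^2$ and $|f^q(w)-w|\le\eta^N$, then
$\|(Df^q(w)-I)^{-1}\|\le\eta^{-d-1}$, while the second derivatives of $f^q$
are at most $\eta^{-1}$. By the quantitative inverse function theorem, $f^q$
has a fixed point within $\eta^{-d-2}|f^q(w)-w|$ of $w$, and its fixed points
are $\eta^{d+3}$-separated. Two points of $P$ have a common period at most
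$H^2$. Since $\log(1/\eta)$ is bounded by a power of $H$, the lemma follows.
\end{proof}

The next lemma contracts a ball along a sequence of linear maps with little
expansion. The shell in which the contraction is cut off is exponentially
thin.

\begin{lemma}\label{linear}
Let $0<\e<1/100$, $c=\e/(40d)$ and $0<\tau\le c$, and let $m$ be large. Let
$A_0=I,A_1,\dots,A_m\in GL(d,\bR)$ satisfy $\|A_jA_i^{-1}\|\le e^{\tau m}$
for $i\le j$. Then there are ellipsoids $E_0\supset\dots\supset E_m$ centered
at $0$ and diffeomorphisms $\psi_0,\dots,\psi_{m-1}$ of $\bR^d$ such that:
\begin{enumerate}
\item[(i)] the norm $\|\cdot\|_*$ with unit ball $E_0$ satisfies
$\|v\|_*\le|v|$ and $|A_mv|\le e^{3\tau m}\|v\|_*$;
\item[(ii)] $\psi_j$ is linear on $E_j$ and maps it into $E_{j+1}$, and
$|A_mv|\le e^{-cm}$ for $v\in E_m$;
\item[(iii)] $\psi_j$ is the identity outside $2E_j\cap(1+e^{-cm})E_0$, and
$\|A_j(D\psi_j-I)A_j^{-1}\|\le9\e$.
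\end{enumerate}
\end{lemma}

\begin{proof}
For a positive definite matrix $Z$ let $E(Z)=\{v:v^TZ^{-1}v\le1\}$. Put
$B_j=(A_j^TA_j)^{-1}$, so that $B_i\le e^{2\tau m}B_j$ for $i\le j$. Let
$\mu_j(Z)$ be the largest $\mu$ with $\mu B_j\le Z$. Consider the system
\begin{gather*}
N_j=e^{-cm}B_m+\sum_{i<j}a_iB_i,\qquad C_j=B_m+\sum_{j\le i<m}a_iB_i,\\
a_j=\e\min\{\mu_j(N_j),\mu_j(C_{j+1})\}\qquad(0\le j<m).
\end{gather*}
Iteration from $a=0$ gives an increasing sequence. It is bounded, by
descending induction on $j$, so it converges to a solution. For each $j$,
either $\det N_{j+1}\ge(1+\e)\det N_j$ or $\det C_j\ge(1+\e)\det C_{j+1}$.
Let $a=\max a_j$. Both $N_m$ and $C_0$ are at most $(1+mae^{2\tau m})B_m$,
and therefore
\[
(1+\e)^{m/2}\le\bigl(e^{cm}(1+mae^{2\tau m})\bigr)^d .
\]
Thus $a\ge e^{6cm}$ for large $m$. Put $E_j=a^{-1/2}e^{\tau m}E(C_j)$. The
inequalities $ae^{-2\tau m}I\le C_0\le2mae^{2\tau m}B_m$ give (i), and
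$C_m=B_m$ gives the bound on $E_m$.

By scaling, it suffices to construct $\psi_j$ for the ellipsoids $E(C_j)$.
Use coordinates in which $B_j=I$, and let $\rho=a_j/\e$. Then
$\rho I\le N_j$ and $\rho I\le C_j$. For $v\in E(C_j+\rho I)\setminus E(C_j)$
define $\theta(v)\in[0,1]$ by $v^T(C_j+\theta\rho I)^{-1}v=1$. With
$u=(C_j+\theta\rho I)^{-1}v$ we have
\[
\nabla\theta=\frac{2u}{\rho|u|^2},\qquad|C_j^{-1}v|\le2|u|.
\]
Extend $\theta$ by $0$ inside and by $1$ outside this shell. Let $\vartheta$
equal $1$ near $0$ and $0$ near $1$, with $0\le\vartheta\le1$ and
$|\vartheta'|\le2$, and put
\[
\psi_j(v)=v-a_j\vartheta(\theta(v))\,C_j^{-1}v .
\]
Then $\|D\psi_j-I\|\le\e+8\e$. On $E(C_j)$ the map equals $C_{j+1}C_j^{-1}$,
which sends $E(C_j)$ into $E(C_{j+1})$. Its support lies in $E(2C_j)$ and in
$E(C_j+N_j)$, and $C_j+N_j\le(1+e^{-cm})C_0$.
\end{proof}

\section{Creating sinks with large basins}

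This section is the proof of Theorem~\ref{closing}, with $\cD$ as in
Lemma~\ref{KS}.

\step{Step 1. Constants.}
Choose $\cU_0$, $\Gamma\ge1$ and $\e<1/100$ so that every $f\in\cU_0$
satisfies $\|Df^{\pm1}\|\le e^\Gamma$, and $f\circ h\in\cU$ whenever $h$ is
$10\e$-close to the identity in $C^1$. An integer $K\ge10$, depending only on
$d$, will be fixed in Step~5. Put
\[
c=\frac{\e}{40d},\quad\kappa=\frac1{100d},\quad\gamma=\frac c{2K},\quad
\sigma=10^{-6}\kappa\gamma,\quad y=\frac{\sigma}{1000\,\Gamma},\quad
\beta=y^2 .
\]
Let $f$, $X$ and $V$ be as in the theorem, with $\vol X>0$. The upper limit
in \eqref{lambda} does not increase when $k$ is replaced by a multiple. So
for some $k$ it is less than $\beta$ on three quarters of $X$. Write
\[
x_t=f^t(x),\qquad\varphi=\beta+\frac1k\log^+\|Df^k\|,\qquad
S(t,t')=\sum_{t\le i<t'}\varphi(x_i).
\]
By submultiplicativity and uniform continuity there are $C_0$ and a small
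$r_0>0$ such that, if $e^{S(t,t')+C_0}|w-x_t|\le r_0$, then
\begin{equation}\label{growth}
\|Df^{t'-t}(w)\|\le e^{S(t,t')+C_0},\qquad
|f^{t'-t}(w)-x_{t'}|\le e^{S(t,t')+C_0}|w-x_t|.
\end{equation}

From now on $m$ is a large integer. Constants denoted by $C$ do not depend on
$m$. Let $H=1000m$, let $\zeta$ and $P$ be as in Lemma~\ref{KS}, and put
\[
b=\lfloor e^{\gamma m}\rfloor,\quad T=\lceil\zeta^{-40d}\rceil,\quad
T_1=\lfloor T/m\rfloor,\quad D(w)=\min\{r_0,\dist(w,P)\}.
\]
We will often use that $\log T$ grows polynomially in $m$ while $b$ grows
exponentially, that $\zeta$ is smaller than any $e^{-Cm}$, and that
\[
e^{100\sigma H}\le b^\kappa,\qquad b^K\le e^{cm/2}.
\]
After discarding at most half of $X$, we may assume that $X\cap P=\emptyset$
and
\begin{equation}\label{small}
S(0,5T)\le10\beta T\qquad(x\in X).
\end{equation}
Our perturbations and sinks will lie within distance $o(1)$ of the forward
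orbit of $X$, hence in $V$.

\step{Step 2. Close approaches to weak periodic orbits.}
Call an orbit in $P$ \emph{weak} if the average of $\varphi$ on it is at most
$\sigma$. Call a time $t\le4T$ \emph{deep} for $x$ if
$D(x_t)\le\exp(-T^{2/3})$. Let $X'$ be the set of $x\in X$ which come within
$\exp(-T^{2/3})$ of a weak orbit by time $4T$, and let $P'$ be the union of
the weak orbits so approached. We first prove the theorem when
$\vol X'\ge\frac12\vol X$.

For $x\in X'$ let $\tau_x(i)$ be the first time with
$\dist(x_t,P')\le e^{-i}$, and let $\Delta=\lceil3\Gamma H\rceil$. The sum of
$\tau_x(i+\Delta)-\tau_x(i)$ over the integers
$i\in[T^{2/3}/4,T^{2/3}/2]$ is at most $4\Delta T$. So there is one such $i$
for which $\tau_x(i+\Delta)-\tau_x(i)\le T^{1/2}$ on half of $X'$. Put
$r=e^{-i}$. In normal coordinates at each point of $P'$ let
$h(v)=e^{-\e\vartheta(|v|/r)}v$, where $\vartheta$ decreases from $1$ on
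$[0,1/2]$ to $0$ near $1$, and $|\vartheta'|\le3$. Then $g=f\circ h\in\cU$.

At the points of $P'$ we have $\|Dg^t\|\le e^{2\Gamma H+C_0-\e t/2}$. So $P'$
consists of sinks of $g$. The nonlinear terms are negligible at scale $r$
during $CH$ iterates, so the basins contain the $2re^{-\Delta}$-neighborhood
of $P'$.

The $f$-orbit and the $g$-orbit of $x$ agree up to time $\tau_x(i)$, when they
are at a position $v$ with $|v|\le r$ near some $p\in P'$. After
$t\le T^{1/2}$ further iterates their positions are $Df^t(p)v$ and
$a_tDf^t(p)v$ with $0<a_t\le1$, up to errors
$r^2\exp(CT^{1/2})=o(re^{-\Delta})$. Hence half of $X'$ lies in the basins,
as required.

We may therefore replace $X$ by $X\setminus X'$. Now every deep time $t$ has
$S(t,t+H)\ge\sigma H/4$. By \eqref{small},
\begin{equation}\label{deep}
\text{each $x\in X$ has at most $40\beta T/\sigma$ deep times.}
\end{equation}
Cut $X$ into finitely many pieces of diameter at most $e^{-T^2}$, and choose
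a point in each. Let $\nu$ give each chosen point the volume of its piece.
Until Step~7, $x$ denotes one of these finitely many points.

\step{Step 3. Districts and markers.}
Take a maximal family $\{w_i\}\subset M\setminus P$ with
$|w_i-w_j|\ge\zeta^2\min\{D(w_i),D(w_j)\}$. Around $w_i$ draw a ball whose
radius is uniformly distributed in $[2\zeta^2D(w_i),3\zeta^2D(w_i)]$, and
remove from it the balls with smaller index. The resulting sets partition
$M\setminus P$; we call them \emph{districts}. The balls have bounded
overlap. So for a given $w$, the ball $B(w,\zeta^4D(w))$ lies in a single
district with probability at least $1-C\zeta^2$. By \eqref{displacement}, any
$H$ consecutive points of an orbit lie in distinct districts.

Give the districts independent uniform labels in $[0,1]$. A point $w$ is a
\emph{marker} if its label is smaller than those of $f^i(w)$ for
$0<|i|\le m$. Two markers on one orbit are more than $m$ iterates apart.

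A time $t$ is \emph{usable} for $x$ if $S(t,t+m)\le\sigma m$ and the ball
$B(x_t,\zeta^5D(x_t))$ consists of markers and lies in one district. It is
\emph{lost} if $[t,t+H)$ contains no usable time. With probability $1-2/1000$
the smallest label in this window is at least $m$ steps from both ends, and
then it gives a marker. The condition on the ball around this marker fails
with probability $o(1)$. By \eqref{small}, the condition on $S$ affects at
most $2\cdot10^4\beta T/\sigma$ windows. So the expected number of lost times
in $[0,4T)$ is at most $9T/1000$. Fix districts and labels for which at least
half of the points $x$, with respect to $\nu$, satisfy
\begin{equation}\label{lost}
\#\{\text{lost times in }[0,4T)\}\le18T/1000,
\end{equation}
and discard the other points.

Let $W$ be a district visited at a usable time, with center $w_i$. Apply
Lemma~\ref{linear} to $A_j=Df^j(w_i)$ and $\tau=2\sigma$. We use normal
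coordinates at $w_i$, and write $\|\cdot\|_W$ for the resulting norm. Since
$f$ is $C^2$, the derivatives $Df^j$ with $j\le m$ vary by at most
$e^{Cm}\zeta^2$ on $B(w_i,4\zeta^2D(w_i))$. So on this ball
\begin{equation}\label{norm}
\begin{gathered}
e^{-2\Gamma m}|w-w'|\le\|w-w'\|_W\le2|w-w'|,\\
|f^m(w)-f^m(w')|\le e^{7\sigma m}\|w-w'\|_W .
\end{gathered}
\end{equation}

\step{Step 4. Loops.}
We show that each orbit can be closed in many ways. Each closing comes with a
lower bound on the other returns of the orbit segment.

\begin{lemma}\label{loops}
For each $x$ there are an integer $\ell_x\le T_1$ and at least
$T/(4\log^2T)$ triples $(n,\ell,r)$, called \emph{loops}, with $n\le3T$,
$H<\ell\le\ell_x$ and $r\ge e^{-2yT}$, such that the following holds. Put
$r_t=re^{-\sigma(t-n+m)}$. For $n\le t\le n+\ell+2H$:
\begin{enumerate}
\item[(L1)] $|x_n-x_{n+\ell}|\le r$;
\item[(L2)] $S(n,t)\le\sigma(t-n)$, and at most half of the times in $[n,t)$
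are lost;
\item[(L3)] $\zeta^{10}D(x_t)\ge r_t$, and $|x_t-x_{t+j}|\ge r_t$ for
$0<j<\ell_x$.
\end{enumerate}
Moreover, one of the following holds:
\begin{enumerate}
\item[(a)] $\ell_x=T_1$, the loops have distinct $n\le T$, and two loops with
$n<n'$ satisfy $r'\ge re^{-\sigma(n'-n+m)}$;
\item[(b)] all loops have the same $n$ and $\ell=\ell_x$, and the numbers
$\log r$ are $1$-separated.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be nondecreasing on $\{0,\dots,N\}$. Call $n$ \emph{good} for $F$ if
$F(t)-F(n)\le\sigma(t-n)$ for $n\le t\le N$. Covering the other $n$ from left
to right by disjoint intervals on which this inequality fails shows that they
number at most $(F(N)-F(0))/\sigma$. Let
\[
F_0(t)=S(0,t)+2\sigma\,\#\{\text{lost times in }[0,t)\}.
\]
A good time for $F_0$ satisfies (L2). By \eqref{small} and \eqref{lost},
$F_0(4T)\le\sigma T/20$.

\emph{Case} (a): $|x_t-x_{t+j}|\ge e^{-yT}$ for all $t\le2T$ and
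$1\le j\le T_1$. Put
\[
\varrho_t=\min\Bigl\{\zeta^{10}D(x_t),\ \min_{1\le j\le T_1}|x_t-x_{t+j}|\Bigr\}.
\]
If $q$ is the period of the point of $P$ nearest to $x_t$, then
\begin{equation}\label{nearP}
|x_t-x_{t+q}|\le2e^{\Gamma H}\dist(x_t,P).
\end{equation}
So $\log\varrho_t\ge-yT-o(T)$ for $t\le2T$. Let
$G(t)=S(0,t)-\log\varrho_t$. By \eqref{growth}, $G(t')\ge G(t)-C_0$ for
$t\le t'$. Hence $G$ is within $C_0$ of its running maximum $\bar G$, and
$\bar G$ increases by at most $2yT$ on $[0,2T]$. All but $T/10$ of the times
$n\le T$ are thus good for $F_0+\bar G$ on $[0,2T]$. They satisfy (L2) and
\[
\varrho_t\ge\varrho_ne^{-\sigma(t-n)-C_0}\qquad(n\le t\le2T).
\]

Consider the times $n\le T$ which are not deep and have
$\varrho_n=\zeta^{10}D(x_n)$. Two of them with $n<n'\le n+T_1$ satisfy
$|x_n-x_{n'}|\ge\zeta^{10}D(x_n)$. There are at most $CT^{2/3}$ dyadic ranges
for $D(x_n)$, and $\#P\le C\zeta^{-d}$. Comparing volumes, the number of
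these times is at most $CmT^{2/3}\zeta^{-11d}=o(T)$. By \eqref{deep}, at
least $T/2$ good times $n\le T$ therefore have $\varrho_n=|x_n-x_{n+\ell}|$
for some $\ell\le T_1$. By \eqref{displacement}, $\ell>H$. The triples
$(n,\ell,\varrho_n)$ are the required loops.

\emph{Case} (b): the assumption of case (a) fails. Choose $n\in[2T,3T]$ which
is good for $F_0$ on $[0,4T]$, and put
\[
a(j)=\min\{yT/2,\,-\log|x_n-x_{n+j}|\},\qquad\Theta=T/\log^2T .
\]
By \eqref{growth} and \eqref{small}, $a(j)=yT/2$ for some $j\le T_1$. Let
$\ell\le T_1$ maximize $a(\ell)-6\Gamma\ell-\Theta\log_2\ell$, and write
$a=a(\ell)$. Then $a\ge yT/3$. If $\ell\le H$, then by \eqref{displacement}
the $yT/(4\Gamma)$ times following $n$ would be deep, contrary to
\eqref{deep}. So $\ell>H$.

For $j\le\ell/2$, maximality gives
$|x_n-x_{n+j}|\ge e^{-a+3\Gamma\ell+\Theta}$. For $\ell/2<j<\ell$ it follows
that
\[
|x_n-x_{n+j}|\ge e^{-\Gamma j}|x_n-x_{n+\ell-j}|-e^{-a}
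\ge\tfrac12e^{-a+2\Gamma\ell+\Theta}.
\]
Hence $|x_t-x_{t+j}|\ge e^{-a+\Theta/2}$ for $0<j<\ell$ and
$n\le t\le n+\ell+2H$. By \eqref{nearP}, also
$\zeta^{10}D(x_t)\ge e^{-a+\Theta/4}$. The triples $(n,\ell,e^{-a+i})$, for
integers $0\le i\le\Theta/4$, are the required loops.
\end{proof}

Let $U(n,t)$ be the number of usable times in $[n,t)$. Condition (L2) implies
\begin{equation}\label{usable}
U(n,t)\ge(t-n-H)/(2H).
\end{equation}

\step{Step 5. Circuits.}
We now place balls along the loops. They are all taken from one family, so
that two of them are disjoint, equal, or very different in size.

Choose $\omega$ uniformly in $[0,1]$, and call the numbers $b^{-i-\omega}$,
$i\in\bZ$, \emph{admissible radii}. For each district $W$ with a norm and
each admissible $s$, take an independent Poisson process of intensity
$s^{-d}$ in the Euclidean space $(\bR^d,\|\cdot\|_W)$. Keep the points that
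have no other point within $3s$, and call the balls of radius $s$ around them
\emph{reserved}. (This is Mat\'ern's hard-core process.) To \emph{test} a
point $w\in W$ at radius $s$ is to ask whether $w$ lies within $s/20$ of the
center of a reserved ball of radius $s$. The answer is yes with a probability
$p>0$ depending only on $d$. It is determined by the process within $4s$ of
$w$.

Fix a loop $(n,\ell,r)$ of $x$. Let $t_0$ be the first usable time from $n$
on, let $t_1<\dots<t_J$ be the usable times in $(t_0,t_0+\ell)$, and let
$t_{J+1}=t_0+\ell$. By \eqref{usable}, $t_j-n\le(2j+1)H$. With probability
$\kappa p$ there is an admissible $s_0\in[rb^\kappa,rb^{2\kappa}]$ and the
test of $x_{t_0}$ at radius $s_0$ succeeds. Assume this, and call the index
$0$ successful. For $j=1,\dots,J+1$ put
\[
\rho_j=s_0e^{S(t_0,t_j)}b^{-3j}.
\]
Let $i$ be the last successful index before $j$, and let $s_j$ be the
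smallest admissible radius with
\begin{equation}\label{radii}
s_j\ge\max\{\rho_j,\ s_ie^{S(t_i,t_j)}b^{-K}\}.
\end{equation}
An index $j\le J$ is \emph{successful} if the test of $x_{t_j}$ at radius
$s_j$ succeeds. In that case the loop \emph{uses}, at time $t_j$, the
reserved ball found by the test. Write $s_j=\rho_jb^{e_j}$. The loop is
\emph{realized} if $e_j\le\min\{j,\log^2T\}$ for $1\le j\le J+1$.

If $e_j\le j$, then (L2) and $t_j-n\le3jH$ give
\begin{equation}\label{taper}
s_j\le rb^{2\kappa}e^{3\sigma Hj}b^{-2j}\le b^{-3j/2}\,r_{t_j+m}.
\end{equation}
Let $1\le j\le J$, and let $t\in[t_0,t_0+\ell)$ be a time other than $t_j$
with $x_t$ in the district $W$ of $x_{t_j}$. By (L3) and \eqref{norm},
\begin{equation}\label{isolated}
\|x_t-x_{t_j}\|_W\ge e^{-7\sigma m}r_{t_j+m}\ge b\,s_j .
\end{equation}
So, as long as $e_j\le j$, each test examines a new part of the Poisson
processes. The tests are then independent trials with success probability
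$p$.

By \eqref{radii}, $e_j\le1+\max\{0,e_i+3(j-i)-K\}$, where $e_0=0$. Iterating,
we see that $e_j>\min\{j,\log^2T\}$ requires a successful index $i=j-h$ with
\[
3h>\min\{j,\log^2T\}-1+(K-1)\,\#\{\text{successful indices in }[i,j)\}.
\]
This forces $h>K/4$, and either $j\le3h$ or $3h\ge\log^2T$. For large $K$ it
also forces fewer than $ph/4$ successes, which has probability at most
$e^{-p'h}$ with $p'=p'(d)>0$. Fix $K$ so large that in addition
$\sum_{h>K/4}3he^{-p'h}\le1/4$. Since $T^2\exp(-p'\log^2T/3)\to0$, each loop
is realized with probability at least $\kappa p/2$.

We can therefore fix $\omega$ and the reserved balls so that the following
holds. There is a set $X_1$, carrying a fraction at least $\kappa p/4$ of the
remaining $\nu$-mass, such that each $x\in X_1$ has a fraction at least
$\kappa p/4$ of its loops realized. From now on we consider only reserved
balls that are used by realized loops. By (L3), \eqref{norm} and
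\eqref{taper}, each of them consists of markers and lies in its district.
Their radii lie in $[e^{-T},1]$.

Say that $x$ is \emph{crowded} in a reserved ball $Q\subset W$ of radius $s$
if $Q\cap\{x_0,\dots,x_{4T}\}$ contains more than $b^{1/8}$ points that are
$s/b$-separated for $\|\cdot\|_W$.

\begin{lemma}\label{count}
Let $x\in X_1$.
\begin{enumerate}
\item[(i)] $x$ is crowded in at most $CTb^{-1/8}$ reserved balls.
\item[(ii)] Each reserved ball is used by at most $b^{1/20}$ realized loops of
$x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In each district take nested grids of cubes of side $s/(2\sqrt d)$, for
admissible $s$, in orthonormal coordinates for $\|\cdot\|_W$. The cubes that
contain one of $x_0,\dots,x_{4T}$ form a forest. The sum over these cubes of
the number of children minus one is at most $4T$. If $x$ is crowded in $Q$,
one of the boundedly many cubes of the corresponding size that meet $Q$ has
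at least $b^{1/8}/C$ children. Each cube meets boundedly many reserved balls
of that size.

(ii) Let $Q$ have radius $s$. Suppose that loops of $x$ use it at times
$t<t'<t+\ell_x$. Then (L3), for the loop that uses it at time $t$, gives
\[
\|x_t-x_{t'}\|_W\ge e^{-7\sigma m}r_{t+m}\ge b^{-3\kappa}s .
\]
All the times in question lie in $2m$ intervals of length $\ell_x$. So there
are at most $Cmb^{3\kappa d}=Cmb^{3/100}$ of them. Fix one such time $t$. A
realized loop that uses $Q$ at time $t$ satisfies
\[
\log s=\log r+S(n,t)-3U(n,t)\log b+O(m\log^2T).
\]
In case (b) this leaves $O(m\log^2T)$ values of $r$. In case (a), subtract
these relations for two loops with $n<n'$. By (a), (L2) and \eqref{usable},
\begin{align*}
O(m\log^2T)&=\log(r'/r)-S(n,n')+3U(n,n')\log b\\
&\ge(\gamma/1000-2\sigma)(n'-n)-O(m).
\end{align*}
This leaves $O(m\log^2T)$ values of $n$.
\end{proof}

Discard the realized loops of $x$ for which $x$ is crowded in the ball $Q_0$
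used at time $t_0$. By Lemma~\ref{count}, each $x\in X_1$ keeps at least
$T/\log^3T$ loops. For each of them, the numbers $\|x_t-x_{t_0}\|_W/s_0$ with
$x_t\in Q_0$ and $t\le4T$ lie in $b^{1/8}$ intervals of length $2/b$. Choose
$u_0\in[1/2,3/4]$ such that
\begin{equation}\label{gap}
\text{none of these numbers lies in }[u_0-b^{-1/4},\,u_0+2b^{-1/4}].
\end{equation}
Let $t_*$ be the first time after $t_0$ with $x_{t_*}\in Q_0$ and
$\|x_{t_*}-x_{t_0}\|_W\le u_0s_0$. By (L1) and \eqref{growth},
$t_*\le t_0+\ell$.

The \emph{circuit} $A$ of the loop has one \emph{cell} for each successful
index $j$ with $t_j<t_*$. The cell has a reserved ball $Q$ of radius $s=s_j$,
a center $z=x_{t_j}$, and a number $u$, equal to $u_0$ if $j=0$ and to $1/2$
otherwise. We write $Q\in A$ and $x_A=x$. Circuits of different loops are
regarded as different.

Give each cell an independent random radius
\[
R=s(u+Y),\qquad Y=\min\{Z,b^{-1/4}\},
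\]
where $Z$ is exponentially distributed with mean $b^{-1/2}$. The closed
$\|\cdot\|_W$-balls around $z$ of radii
\[
R-s/b,\qquad R,\qquad R+s/b,\qquad R+5s/b
\]
are the \emph{core}, the \emph{body}, the \emph{support} and the \emph{zone}
of the cell. They lie in $Q$. We note that
\begin{equation}\label{conflict}
\begin{gathered}
\text{if the supports of two cells meet,}\\
\text{the center of one lies in the zone of the other.}
\end{gathered}
\end{equation}
Indeed, the two cells lie in the same district. If their reserved balls have
the same radius $s$, they coincide, and the centers are within $s/10$.
Otherwise the smaller radius is at most $1/b$ times the larger one.

\step{Step 6. Choosing circuits.}
Let $\nu_1$ be the normalized restriction of $\nu$ to $X_1$. A point
$x\in X_1$ \emph{touches} a cell at a time $0\le t\le4T$ if $x_t$ lies in its
zone. Let $\pi_A(x)$ be the probability that $x$ touches some cell of $A$. If
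$A$ shares a reserved ball with a circuit of $x$, then $\pi_A(x)=1$. In
particular $\pi_A(x_A)=1$. Put
\[
\eta(Q)=\nu_1\{x:x\text{ is crowded in }Q\},\qquad
\eta(A)=\sum_{Q\in A}\eta(Q).
\]

\begin{lemma}\label{weights}
There are numbers $p_A\in[0,1/4]$ such that $L(x)=\sum_Ap_A\pi_A(x)$ has the
following properties:
\[
L(x_A)\le\tfrac14\ \text{ if }p_A>0,\qquad
\nu_1\{L>\tfrac18\}\ge\tfrac12,\qquad
\sum_Ap_A\eta(A)\le\tfrac1{1600}.
\]
\end{lemma}

\begin{proof}
For a vector $(p_A)$ with entries in $[0,1]$ let
$\theta=\max\{0,1-4L\}$ and
\[
\Phi_A=\max\Bigl\{L(x_A)-\tfrac14,\ \ \eta(A)-\tfrac1{100}\int\theta\pi_A\,d\nu_1\Bigr\}.
\]
By Brouwer's theorem, the map $p_A\mapsto\min\{1,\max\{0,p_A-\Phi_A\}\}$ has a
fixed point. There $\Phi_A\le0$ if $p_A>0$. This gives the first property,
and also $p_A\le L(x_A)\le1/4$. It gives the third property too, since
\[
\sum_Ap_A\eta(A)\le\frac1{100}\int\theta L\,d\nu_1\le\frac1{1600}.
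\]
As no $p_A$ equals $1$, we have $\Phi_A\ge0$ for all $A$.

Suppose that $X_2=\{L\le1/8\}$ has $\nu_1(X_2)>1/2$. Let $\mu(Q)$ be the
$\nu_1$-measure of the set of $x\in X_2$ that have a circuit containing $Q$.
If $x_A\in X_2$, then $\Phi_A\ge0$ implies $\eta(A)\ge\mu(Q)/200$ for all
$Q\in A$. Hence $\sum_{Q\in A}\eta(Q)/\mu(Q)\ge1/200$. Sum over these
circuits with weights $\nu_1(x_A)$ and use Lemma~\ref{count}:
\[
\frac{T}{400\log^3T}\le\sum_{A:\,x_A\in X_2}\nu_1(x_A)
\sum_{Q\in A}\frac{\eta(Q)}{\mu(Q)}
\le b^{1/20}\sum_Q\eta(Q)\le CTb^{1/20-1/8}.
\]
This is false for large $m$.
\end{proof}

\emph{Choose} each circuit $A$ with probability $p_A$, independently of the
other circuits and of the radii. A chosen circuit $A$ \emph{survives} if
$x_A$ touches no other chosen circuit. Order the touches of $x$ with cells of
chosen circuits by time. Break ties by a fixed order of the circuits and of
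the cells within each circuit. Say that $x$ is \emph{caught} if its first
touch takes place in the core of a cell of a surviving circuit.

\begin{lemma}\label{caught}
For some outcome of the choices and the radii, the caught points have
$\nu_1$-measure at least $1/30$.
\end{lemma}

\begin{proof}
If $L(x)>1/8$, then $x$ touches a chosen circuit with probability at least
$1-e^{-1/8}>1/9$. We estimate the three ways in which the first touch can
fail.

First, the circuit may not survive. Condition on the time and the circuit $A$
of the first touch. For each $A'\ne A$ this imposes only that $A'$ is not
touched earlier, an event of probability at least $1-p_{A'}\ge3/4$. By
independence, the conditional probability that $A$ does not survive is at
most $\frac43L(x_A)\le\frac13$.

Second, $x$ may be crowded in a reserved ball of a chosen circuit. The
$\nu_1$-average of this probability is at most $1/1600$.

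Third, the touch may miss the core. Fix a cell of a circuit $A$, and suppose
that $x$ visits its reserved ball $Q$ and is not crowded there. Condition on
everything except the variable $Y$ of this cell, with $A$ chosen. The first
touch is with this cell exactly when $Y\ge y_0$, for some number $y_0$. The
normalized distances $\|x_t-z\|_W/s$ of the visits to $Q$ lie in $b^{1/8}$
intervals of length $2/b$. So for the touch to miss the core, $Y$ must lie in
$[y_0,\infty)$ and in one of $b^{1/8}$ intervals of length $8/b$. On
$[y_0,\infty)$ the density of $Z$ is at most $b^{1/2}\bP(Z\ge y_0)$. The
conditional probability of failure is therefore at most
\[
8b^{-3/8}\,\bP(Y\ge y_0)+\exp(-b^{1/4}).
\]
Now sum over the cells. The first terms contribute at most $8b^{-3/8}$. For
the second terms, note that $\sum_{A\ni Q}p_A\le1/4$, by the bound on
$L(x_A)$ for one such $A$ with $p_A>0$. Also $x$ visits at most $5T^2$
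reserved balls. Since $T^2\exp(-b^{1/4})\to0$, the third failure has
probability $o(1)$.

The expected measure of the caught points is thus at least
$\frac12\cdot\frac19\cdot\frac23-\frac1{1600}-o(1)>\frac1{30}$.
\end{proof}

\step{Step 7. The perturbation.}
Fix this outcome, and consider only the cells of surviving circuits. Their
supports are pairwise disjoint. For different circuits this follows from
\eqref{conflict} and survival. Within one circuit it follows from
\eqref{conflict}, \eqref{isolated}, \eqref{gap} and the choice of $t_*$. The
supports $\Sigma$ consist of markers, so all the sets $f^j(\Sigma)$ with
$0\le j<m$ are pairwise disjoint.

For each cell, transport the ellipsoids $E_j$ and the maps $\psi_j$ of its
district by $v\mapsto z+Rv$, keeping their names. Then $E_0$ is the body, and
each $\psi_j$ is supported in $\Sigma$. Let
\[
h=f^j\circ\psi_j\circ f^{-j}\quad\text{on }f^j(\Sigma),\ 0\le j<m,
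\]
let $h$ be the identity elsewhere, and put $g=f\circ h$. By
Lemma~\ref{linear}, $\|Dh-I\|\le9\e+e^{Cm}\zeta^2$, so $g\in\cU$. On $\Sigma$
we have $g^m=f^m\circ\psi_{m-1}\circ\dots\circ\psi_0$. A point outside the
sets $f^j(\Sigma)$ follows its $f$-orbit until it enters a support.

\begin{lemma}\label{sinks}
Each surviving circuit carries a sink of $g$. Its basin contains the sets
$f^j(E_j)$, $0\le j\le m$, of every cell of the circuit.
\end{lemma}

\begin{proof}
Let $x=x_A$, and consider the cell of $A$ at time $t_i$. Let $t'$ be the time
of the next cell, and let $s'$ be the radius of its reserved ball. For the
last cell we take $t'=t_*$, and the next cell is the first one. Since
$x_{t_i}$ and $x_{t'}$ are markers, $t'>t_i+m$.

For $w\in E_m$ put $w_t=f^{t-t_i}(w)$. By Lemma~\ref{linear} and
\eqref{growth},
\[
|w_t-x_t|\le\delta_t:=2s_ie^{-cm+S(t_i,t)+C_0}\qquad(t_i+m\le t\le t').
\]
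By \eqref{radii},
\begin{equation}\label{delta}
\delta_t\le b^{1-K}s_j\qquad\text{if }t_{j-1}<t\le t_j .
\end{equation}
Since $s_j\le s_0$, we get $\delta_{t'}\le b^{1-K}s'$ for the last cell as
well. So $w_{t'}$ lies in the core of the next cell; for the last cell we use
\eqref{gap}.

We claim that $w_t$ lies in no support for $t_i+m\le t<t'$. Suppose that it
lies in the support of a cell of a surviving circuit $A'$, with center $z''$
and reserved radius $s''$.

If $\delta_t\le s''/b$, then $x_t$ lies in the zone of that cell. For
$A'\ne A$ this contradicts the survival of $A$. For $A'=A$ it contradicts
\eqref{isolated}, or \eqref{gap} and $t<t_*$.

Now let $s''<b\delta_t$. Both $w_t$ and $w_{t'}$ are markers, so $t+m<t'$. By
\eqref{norm},
\[
|f^m(z'')-x_{t+m}|\le b^2\delta_{t+m}.
\]
If $A'=A$, then $z''=x_{t''}$ with $0<|t''-t|<\ell$. By \eqref{delta} and
\eqref{taper} the right side is less than $r_{t+m}$, which contradicts (L3).
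If $A'\ne A$, then \eqref{growth} gives
$|f^{t'-t}(z'')-x_{t'}|\le b^{4-K}s'$. So the orbit of $x_{A'}$ enters a zone
of $A$ by time $3T+H+2T_1\le4T$. This contradicts the survival of $A'$, and
the claim is proved.

Thus $g^{t'-t_i}$ maps the body of the cell into the core of the next cell,
and the orbits of the sets $f^j(E_j)$ arrive there too. On the body,
$\psi_{m-1}\circ\dots\circ\psi_0$ is affine with image in $E_m$. By
\eqref{growth}, the derivative of $g^{t'-t_i}$ is therefore at most
$b^{2-K}s'/s_i$ in the norms of the two districts. Going around the circuit,
we obtain a contraction of the first body into its interior. Its fixed point
gives the sink.
\end{proof}

Let $B$ be the union of the basins of these sinks. Let $B'$ be the union, over
all cells, of the sets $f^j(2E_j\cap\Sigma)$ with $0<j<m$. The sets $f^j(E_j)$
are disjoint and lie in $B$, and the Jacobian of $f^j$ is almost constant on a
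district. Hence $\vol B'\le2^{d+1}\vol B$.

A point of $f^j(\Sigma)\setminus B'$ with $0<j<m$ is not affected by the
remaining maps $\psi_j,\dots,\psi_{m-1}$. So every point outside $B'$ follows
its $f$-orbit until it first lies in a support. Now let $x$ be caught, and let
$x'$ belong to the piece of $X$ that $x$ represents. Up to time $4T$ their
$f$-orbits are $e^{-T^2+4\Gamma T}$-close, which is much less than all the
margins $s/b$. So the $f$-orbit of $x'$ meets no support before it enters the
body of a cell. Hence $x'\in B\cup B'$, and
\[
(1+2^{d+1})\vol B\ge\nu(X_1)/30 .
\]
Each reduction of $X$ kept a fraction of its volume that depends only on $d$.
This completes the proof of Theorem~\ref{closing}.\qed

\section{Generic diffeomorphisms}

For integers $k,N\ge1$ and rational $\beta>0$ consider the open sets
\begin{align*}
F_g(\beta,N)&=\{x:\|Dg^n(x)\|>e^{\beta n}\text{ for some }n\ge N\},\\
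G_g(k,\beta,N)&=\Bigl\{x:\sum_{t<n}\tfrac1k\log^+\|Dg^k(g^t(x))\|>\beta n
\text{ for some }n\ge N\Bigr\}.
\end{align*}
Let $O_g$ be one of these sets, or $\Sink(g)$. A compact subset of $O_f$ lies
in $O_g$ for all $g$ near $f$. So $\vol O_g$ is lower semicontinuous in $g$,
and its points of continuity form a residual set. At such a point $f$,
\begin{equation}\label{continuity}
\vol(O_g\setminus O_f)\to0\qquad\text{as }g\to f.
\end{equation}
Let $\cR$ be the set of Kupka--Smale diffeomorphisms at which all these
countably many functions are continuous.

Write $\chi_1$ for the largest Lyapunov exponent. The \emph{limit measures} of
$x$ are the accumulation points of its empirical measures. They form a compact
set, on which the continuous functions
$\mu\mapsto\int\frac1k\log^+\|Df^k\|\,d\mu$ decrease to $\int\chi_1^+\,d\mu$
along $k=2^j$. By Dini's theorem,
\begin{equation}\label{dini}
\lambda(f,x)=0\quad\text{if $\chi_1\le0$ almost everywhere for each limit
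measure of $x$.}
\end{equation}
We also use the following consequence of Pliss's lemma (see \cite{Pl},
\cite{Ar}): an ergodic measure of a $C^1$ diffeomorphism whose exponents are
all negative is carried by a sink.

\begin{proposition}\label{exponents}
Let $f\in\cR$ and $Z=\{x\notin\Sink(f):\chi(f,x)\le0\}$. Then
$\lambda(f,x)=0$ for almost every $x\in Z$.
\end{proposition}

\begin{proof}
We ignore the countably many periodic points. Fix a rational $\beta>0$ and
$\delta>0$. Choose $N$ with $\vol(Z\cap F_f(\beta,N))<\delta$. By
\eqref{continuity}, $\vol(Z\cap F_g(\beta,N))<2\delta$ for all $g$ in some
neighborhood of $f$.

Cover $M$ by balls of radius $\rho$ whose doubles have bounded overlap. In
normal coordinates on each ball take the $d^2$ linear vector fields
$v_j\partial_i$, and cut them off in the double. Multiply these fields by
independent coefficients $\xi=\pm\e_1e^{-U}$, where the sign is fair and $U$
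is uniform in $[0,L]$. Let $h$ be the Riemannian exponential of their sum, and
let $g=f\circ h$. If $\e_1$ is small, $g$ lies in the above neighborhood for
all $L$ and all small $\rho$.

For real $a,a'$ we have
$\bE\log|a+\xi a'|=\frac12\bE\log|a^2-\xi^2a'^2|$. Since
$\log(1-e^{-2|u|})$ is integrable on $\bR$, it follows that
\begin{equation}\label{random}
\bE\log|a+\xi a'|\ge\max\{\log|a|,\ \log|a'|+\log\e_1-L\}-C/L .
\end{equation}

Fix $x\in Z$ and $n$. As $\rho\to0$, the first $n$ points of the $g$-orbit of
$x$ tend to the distinct points $x_0,\dots,x_{n-1}$. So different coefficients
are met at different times, and $Dg^n(x)=\Pi_n+o(1)$, where
\[
\Pi_n=Df(x_{n-1})(I+B_{n-1})\cdots Df(x_0)(I+B_0).
\]
Given the coefficients met before time $t$, the matrix $B_t$ is a sum of
boundedly many fixed matrices multiplied by independent copies of $\xi$. These
matrices include the $d^2$ elementary matrices of an orthonormal basis.

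Consider the block of times $[t,t+k)$ and a unit vector $v$ at $x_t$,
determined by the earlier coefficients. Let $v'$ be its image under the
corresponding factors of $\Pi_n$. Choose a unit covector $\ell$ with
$\|\ell\circ Df^k(x_t)\|=\|Df^k(x_t)\|$. One elementary matrix $E$ in $B_t$
satisfies $|\ell(Df^k(x_t)Ev)|\ge\|Df^k(x_t)\|/d$. Integrate $\log|\ell(v')|$
over the coefficients in reverse order of time, leaving the coefficient of $E$
until last. Apply the first bound in \eqref{random} to all the other
coefficients, and the second bound to that one. We obtain
\[
\bE\log|v'|\ge\log\|Df^k(x_t)\|-Ck/L-L-\log(d/\e_1).
\]
Choose $L$ and then $k$, independently of $x$ and $n$, so that the loss is at
most $\beta k$. Put $\phi_k=\frac1k\log\|Df^k\|$. Taking the best of the $k$
ways to divide $[0,n)$ into blocks gives
\[
\bE\log\|\Pi_n\|\ge\sum_{t<n}\phi_k(x_t)-\beta n-Ck .
\]

Let $Z'$ be the set of $x\in Z$ with
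$\limsup\frac1n\sum_{t<n}\phi_k(x_t)>4\beta$. For $x\in Z'$ there is $n\ge N$
with $\bE\log\|\Pi_n\|\ge3\beta n$. Also $\log\|\Pi_n\|\le Cn$, with $C$
depending only on $f$. So $\|\Pi_n\|\ge e^{2\beta n}$ with probability at
least $\beta/C$, and hence
\[
\liminf_{\rho\to0}\bP\bigl(x\in F_g(\beta,N)\bigr)\ge\beta/C .
\]
By the theorems of Fatou and Fubini, $\vol Z'\le2C\delta/\beta$.

For $x\in Z\setminus Z'$, every limit measure $\mu$ satisfies
$\int\chi_1\,d\mu\le\int\phi_k\,d\mu\le4\beta$. Let $\delta\to0$ and then
$\beta\to0$. For almost every $x\in Z$ we find that $\int\chi_1\,d\mu\le0$ for
all limit measures. No ergodic component of such a measure has $\chi_1<0$,
since $\omega(x)$ contains no sink. Thus $\chi_1=0$ almost everywhere for each
of them, and \eqref{dini} applies.
\end{proof}

We can now prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
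Let $f\in\cR$, and suppose that the set $Z$ of Proposition~\ref{exponents} has
volume $a>0$. Choose $\delta>0$ with $c_d(a/2-3\delta)>2\delta$. Let $\cU$ be a
neighborhood of $f$ on which $\vol\Sink(g)\le\vol\Sink(f)+\delta$. Take $\beta$
and $\cU_0$ from Theorem~\ref{closing}; we may assume that $\beta$ is rational.

By Proposition~\ref{exponents} there are $k$ and $N$ such that
$Z_1=Z\setminus G_f(k,\beta/2,N)$ has volume at least $a/2$. Choose a compact
set $K_0\subset\Sink(f)$ with $\vol K_0\ge\vol\Sink(f)-\delta$. By
\eqref{continuity} there is $f'\in\cD\cap\cU_0$ such that
\[
K_0\subset\Sink(f'),\qquad\vol\bigl(Z_1\cap G_{f'}(k,\beta/2,N)\bigr)\le\delta .
\]
Since $Z_1$ is disjoint from $K_0$, we have
$\vol(Z_1\cap\Sink(f'))\le2\delta$. So
\[
X=Z_1\setminus\bigl(G_{f'}(k,\beta/2,N)\cup\Sink(f')\bigr)
\]
has volume at least $a/2-3\delta$, and $\lambda(f',\cdot)<\beta$ on $X$.

The closure of the forward $f'$-orbit of $K_0$ has a compact neighborhood
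contained in $\Sink(f')$. Let $V$ be the complement of this neighborhood, and
apply Theorem~\ref{closing} to $f'$, $X$ and $V$. For the resulting $g\in\cU$
we still have $K_0\subset\Sink(g)$, and $K_0$ is disjoint from the basins of
the new sinks. Therefore
\[
\vol\Sink(g)\ge\vol\Sink(f)-\delta+c_d(a/2-3\delta)>\vol\Sink(f)+\delta,
\]
which contradicts the choice of $\cU$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (i), the limit measures of a point $x\in W^s(\Lambda)$ are carried by
$\Lambda$. By \eqref{dini} and \eqref{lambda}, $\chi(f,x)\le0$. So almost every
such point converges to a sink, which must lie in $\Lambda$. Conversely, the
basin of a sink has positive volume.

In (ii), suppose that $\mu$ is physical and $\chi_1\le0$ holds $\mu$-almost
everywhere. Then $\chi(f,x)\le0$ for every $x$ whose empirical measures
converge to $\mu$. By Theorem~\ref{main} one of these points converges to a
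sink, and this sink carries $\mu$.
\end{proof}

\begin{thebibliography}{AMS}

\bibitem[ABC]{ABC} F. Abdenur, C. Bonatti and S. Crovisier, \emph{Nonuniform
hyperbolicity for $C^1$-generic diffeomorphisms}, Israel J. Math. 183 (2011),
1--60.

\bibitem[AH]{AH} R. Aharoni and R. Holzman, \emph{Fractional kernels in
digraphs}, J. Combin. Theory Ser. B 73 (1998), 1--6.

\bibitem[Ar]{Ar} V. Ara\'ujo, \emph{Sinks and sources for $C^1$ dynamics whose
Lyapunov exponents have constant sign}, arXiv:1806.05245.

\bibitem[AMS]{AMS} A. Arbieto, C. Morales and B. Santiago, \emph{On Araujo's
theorem for flows}, arXiv:1307.5796.

\bibitem[AB]{AB} A. Avila and J. Bochi, \emph{A generic $C^1$ map has no
absolutely continuous invariant probability measure}, Nonlinearity 19 (2006),
2717--2725.

\bibitem[Bo]{Bo} J. Bochi, \emph{Genericity of zero Lyapunov exponents},
Ergodic Theory Dynam. Systems 22 (2002), 1667--1696.

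\bibitem[BC]{BC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et
g\'en\'ericit\'e}, Invent. Math. 158 (2004), 33--104.

\bibitem[BD]{BD} C. Bonatti and L. J. D\'\i az, \emph{On maximal transitive
sets of generic diffeomorphisms}, Publ. Math. IH\'ES 96 (2002), 171--197.

\bibitem[BR]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A
flows}, Invent. Math. 29 (1975), 181--202.

\bibitem[Bu]{Bu} D. Burguet, \emph{Entropy of physical measures for $C^\infty$
smooth systems}, arXiv:1812.04308.

\bibitem[GGS]{GGS} P. Guarino, P.-A. Guih\'eneuf and B. Santiago, \emph{Dirac
physical measures on saddle-type fixed points}, arXiv:1909.02172.

\bibitem[KH]{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential
estimates on growth of the number of periodic points for prevalent
diffeomorphisms I}, Ann. of Math. 165 (2007), 89--170.

\bibitem[LS]{LS} N. Linial and M. Saks, \emph{Low diameter graph
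decompositions}, Combinatorica 13 (1993), 441--454.

\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. of Math.
116 (1982), 503--540.

\bibitem[Mi]{Mi} V. M. Millionshchikov, \emph{A proof of the attainability of
the central exponents of linear systems}, Sibirsk. Mat. Zh. 10 (1969),
99--104.

\bibitem[Pa]{Pa} J. Palis, \emph{A global view of dynamics and a conjecture on
the denseness of finitude of attractors}, Ast\'erisque 261 (2000), 335--347.

\bibitem[Pl]{Pl} V. A. Pliss, \emph{On a conjecture of Smale},
Differ. Uravn. 8 (1972), 268--282.

\bibitem[Pu]{Pu} C. Pugh, \emph{The closing lemma}, Amer. J. Math. 89 (1967),
956--1009.

\bibitem[SW]{SW} R. Shafikov and C. Wolf, \emph{Stable sets, hyperbolicity and
dimension}, arXiv:math/0306282.

\bibitem[Yo]{Yo} Y. Yomdin, \emph{A quantitative version of the Kupka--Smale
theorem}, Ergodic Theory Dynam. Systems 5 (1985), 449--472.

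\end{thebibliography}

\end{document}
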